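\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Dec}{Dec}

\title{Dynamic Dictionary with Inverse-Polynomial Wasted Bits per Key\\ and Worst-Case Constant Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The redundancy of a dictionary is the number of bits it uses beyond the information-theoretic minimum. Static dictionaries on $n$ keys can combine redundancy $n^{1-\Omega(1)}$ with worst-case constant query time~\cite{HLYZZ}. The state-of-the-art dynamic dictionaries with constant query time have redundancy $n/\poly\log n$~\cite{LLYZ24}.

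We show that polynomial savings and worst-case constant queries are compatible with fast updates. For a universe of size $n^{1+\Theta(1)}$, we give a word-RAM dictionary with redundancy $n^{1-\Omega(1)}$ that answers every query in $O(1)$ worst-case time, and supports insertions and deletions in $(\log n)^{O(\log\log n)}$ expected time. The construction makes every bucket hold a fixed number of keys by removing randomly chosen ones. It then recovers the entropy of these choices as constant-time memory, using the randomized encodings of $\mathrm{NC}^0$ cryptography.
\end{abstract}

\section{Introduction}

A dictionary stores at most $n$ pairs, each consisting of a distinct key from $[U]$ and a value from $[V]$. A query asks whether a given key is present and, if so, for its value. A dynamic dictionary also supports insertions and deletions. Any dictionary needs
\[
\mathcal B(U,V,n)=\log\binom Un+n\log V
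\]
bits. The excess $R$ over this bound is the \emph{redundancy}, and $R/n$ is the number of \emph{wasted bits per key}. Since the work of Fredman, Koml\'os and Szemer\'edi~\cite{FKS}, the benchmark for queries has been constant time in the worst case. How little redundancy does this benchmark allow?

In the static case, P\v{a}tra\c{s}cu~\cite{Pat} achieved $R=n/\poly\log n$. Yu~\cite{Yu} reached $R=n^{\gamma}$ for any constant $\gamma>0$, but with constant \emph{expected} query time. Hu, Liang, Yu, Zhang and Zhou~\cite{HLYZZ} then restored the worst-case guarantee by different methods.

In the dynamic case, Bender et al.~\cite{BFKKL} obtained $R=O(n\log^{(k)}n)$ with $O(k)$-time updates and constant-time queries. Li, Liang, Yu and Zhou~\cite{LLYZ24} obtained any $R\ge n/\poly\log n$ with update time $O(\log^*n+\log(n/R))$, which is optimal~\cite{LLYZ23}. Their queries take constant expected time, and constant worst-case time when $R\ge n/\log^{0.1}n$. Polynomial savings have been much more expensive. Hashing into the compressed treaps of Kuszmaul, Liang and Zhou~\cite{KLZ} gives polylogarithmic query time. Hashing into static dictionaries, and rebuilding one of them per update, gives polynomial update time.

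Our main result reduces the wasted bits per key from $1/\poly\log n$ to $n^{-\Omega(1)}$, with worst-case constant queries and quasi-polylogarithmic updates.

\begin{theorem}\label{thm:main}
Let $U=n^{1+\Theta(1)}$ and $V\le\poly(n)$. There are a constant $\delta>0$ and a dynamic dictionary, in the word RAM with word size $\Theta(\log n)$, such that:
\begin{itemize}[nosep]
\item every query is answered correctly in $O(1)$ worst-case time;
\item every insertion and deletion takes $(\log n)^{O(\log\log n)}$ expected time;
\item at any given time, with high probability, the space is $\mathcal B(U,V,n)+O(n^{1-\delta})$ bits, including lookup tables, hash functions and working memory.
\end{itemize}
\end{theorem}

As usual, the updates are chosen independently of the random bits. We do not match the lower bound on the update time, which is $\Omega(\log n)$ at this redundancy~\cite{LLYZ23}. Closing that gap, and reaching redundancy $n^\gamma$ for every $\gamma>0$, remain open under worst-case constant queries.

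The proof builds on several earlier ideas. Splitting a bucket into a fixed-size part and a small remainder appears in~\cite{Yu,LLYZ24}. Recovering the entropy of an encoder's random choices is \emph{bits-back coding}~\cite{HvC}, which Severo et al.~\cite{STKMU} applied to multisets. Hu et al.~\cite{HLYZZ} used an array of ordinary data to spread one slow \emph{linear} query over many fast ones. We do the same for nonlinear computations, using the perfect randomized encodings of Ishai and Kushilevitz~\cite{IK} and Applebaum, Ishai and Kushilevitz~\cite{AIK}. The main new ingredient is a bits-back code for sets that can be queried and updated locally.

\subsection{Organization}
Section~\ref{sec:overview} outlines the construction. Section~\ref{sec:local} develops three encodings. Section~\ref{sec:index} uses them to store a set of short random identifiers, and Section~\ref{sec:dict} derives Theorem~\ref{thm:main}. Two arithmetic lemmas are proved in the appendices.

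\section{Overview}\label{sec:overview}

We hash the keys into groups of $m=n^{\Theta(1)}$ keys. Padding each group to exactly $m$ keys wastes an inverse-polynomial fraction of the space. As in~\cite{LLYZ24}, a key is split into a short \emph{ID} and a \emph{quotient}. The task is to store the IDs of a group almost losslessly, in an \emph{index} that maps them to addresses in an array of quotients and values.

\subsection{Buckets of Fixed Size}
A bucket with a known, polylogarithmic number of IDs can be stored almost losslessly. But bucket sizes fluctuate, and locating buckets by prefix sums in constant time costs too much redundancy~\cite{PV}. We therefore remove the fluctuations. The buckets are the leaves of a tree of depth $O(\log\log n)$. At each node we peel off the children one at a time. Each peeling step removes a fixed total number of random IDs, some from the child and the others from its later siblings, so that both sides are left with prescribed sizes. The removed IDs are written down explicitly, in objects called \emph{balls}.

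A query must find out whether some ball holds its ID. The balls of one level are polynomially sparse, which lets us store their positions in a \emph{pointer table} that can be read in both directions. A small directory then tells the query which single level to consult.

\subsection{Getting the Bits Back}
This representation also records which IDs were removed, and in what order. To avoid paying for that, we let a string $Z$, the \emph{payload}, drive all the choices. The memory is then an almost lossless encoding of the set together with $Z$.

A bit of $Z$ is slow to read, but a small branching program computes it. A randomized encoding expands such a bit into a block in which every bit takes $O(1)$ probes to read. The expansion is paid for exactly by the mask bits that we store. Together the blocks form a string $Y$ of fast memory, which we fill with quotient bits of another group. The index itself never lives in $Y$, so queries do not recurse.

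\subsection{Updates}
With $Z$ fixed, replacing one ID at a node disturbs $O(\log n)$ of its children in expectation. Over all levels this gives the bound $(\log n)^{O(\log\log n)}$. One difficulty remains: a write to a pointer table takes polynomial time. We keep only the leading bits of each position in the table, and arrange that these bits almost never change, even when a ball starts or stops holding an ID.

\section{Local Encodings}\label{sec:local}

In Sections~\ref{sec:local} and~\ref{sec:index}, $L$ is a sufficiently large integer, $\eps=2^{-30L}$, and $[r]=\{0,\dots,r-1\}$. Memory is a fixed list of \emph{digits}. A digit ranges over $[r]$ for a fixed radix $r\le2^{O(L)}$, and its \emph{size} is $\log r$. A function of the memory and of an $O(L)$-bit argument is \emph{local} if it can be computed with $O(1)$ adaptive probes to digits. We allow data-independent tables of size $2^{O(L)}$. By tabulating its decision trees, we can evaluate a local function in $O(1)$ worst-case time.

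\subsection{Small Sets and Permutations}
The following lemma uses the techniques of~\cite{Pat,DPT,Yu} and is proved in Appendix~\ref{app:small}.

\begin{lemma}\label{lem:small}
Let $t\le\poly(L)$, and let $u$ be a power of two with $1/\eps\le u\le2^{O(L)}$.
\begin{enumerate}[label=(\alph*),nosep]
\item There is a family of \emph{admissible} $t$-subsets of $[u]$ such that $t$ independent uniform elements form an admissible set with probability $1-\eps\poly(L)$. Admissible sets can be stored in size $\log(u^t/t!)+\eps\poly(L)$ so that rank and select are local.
\item For some $P$ with $t\le P\le tL$, the permutations $\pi$ of $[P]$ can be stored in size $\log P!+\eps\poly(L)$ so that $\pi$ and $\pi^{-1}$ are local.
\end{enumerate}
In both cases encoding takes $\poly(L)$ time.
\end{lemma}

\subsection{Randomized Encodings}
Call a function \emph{easy} if it is computable in space logarithmic in its input length. Easy functions are closed under composition, include division and iterated multiplication of integers~\cite{HAB}, and have polynomial-size branching programs.

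\begin{lemma}[\cite{IK,AIK}]\label{lem:re}
Let $f:\{0,1\}^\ell\to\{0,1\}$ be easy. For some $\sigma\le\poly(\ell)$ there are functions $\Phi:\{0,1\}^\ell\times\{0,1\}^\sigma\to\{0,1\}^{\sigma+1}$ and $\Dec:\{0,1\}^{\sigma+1}\to\{0,1\}$ such that:
\begin{enumerate}[label=(\alph*),nosep]
\item each output bit of $\Phi$ depends on $O(1)$ input bits;
\item for every $x$, the map $\Phi(x,\cdot)$ is a bijection onto $\Dec^{-1}(f(x))$;
\item $\Dec$ and the inverse of this bijection are computable in $\poly(\ell)$ time.
\end{enumerate}
\end{lemma}

We call the second argument of $\Phi$ the \emph{mask}. By (b), $\Dec$ is balanced. To make (c) explicit, we recall the construction. A branching program gives a matrix $A(x)$ over $\mathbb F_2$, affine in $x$, with ones on the subdiagonal, zeros below it, and determinant $f(x)$. Every matrix of this shape and determinant is uniquely $R_1A(x)R_2$, where $R_1,R_2$ are upper unitriangular and $R_2$ differs from the identity only in its last column. Gaussian elimination finds $R_1$ and $R_2$. Each free entry of the product is a sum of monomials $\mu_1+\dots+\mu_t$ of degree at most three. It is output as the bits $\mu_i+\rho_{i-1}+\rho_i$, where $\rho_0=\rho_t=0$. The mask consists of $R_1$, $R_2$ and the remaining $\rho_i$.

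\subsection{Pointer Tables}

\begin{lemma}[Pointer table]\label{lem:table}
Let $d$ be a constant and $K=2^\kappa$ with $L\le K\le2^{O(L)}$, and put $s=\lceil30L/\kappa\rceil$. An array of at most $K^d$ entries with values in $[K^{d+2}]$, together with a payload of some length at most $K^{d+1}L^{O(d)}$, can be stored with no redundancy, unless the array is \emph{crowded}. Independent uniform values are crowded with probability at most $dK^d\eps$. Moreover:
\begin{enumerate}[label=(\alph*),nosep]
\item Each entry has a \emph{tag} in $[s]^d$, and entries of equal value have distinct tags. The value and tag of an entry are local. So is the entry, if any, with a given value and tag.
\item Each payload bit is an easy function, not depending on $d$, of $O(K^2)$ local bits.
\item Changing $t$ values or payload bits takes $tK\poly(L)$ time. It changes at most $t\poly(L)$ tags, and changes the local bits in (b) for at most $t\poly(L)$ payload bits. These are reported.
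\end{enumerate}
\end{lemma}

\begin{proof}
Name each entry by a vector $i=(i_1,\dots,i_d)\in\mathbb F_K^d$. Write its value as $(g,x_1,\dots,x_d)$ with $g\in[K^2]$ and $x_j\in\mathbb F_K$. The array is crowded if, for some $j$, more than $s$ entries agree on $(g,x_1,\dots,x_{j-1},i_{j+1},\dots,i_d)$. There are $dK^{d+1}$ such tuples. Each has at most $K^j$ candidate entries, which match independently with probability $K^{-j-1}$. So the probability of crowding is at most $dK^{d+1}K^{-s-1}\le dK^d\eps$.

Each entry stores its $g$. The rest is encoded in rounds $j=1,\dots,d$, which also define the tag $(\tau_1,\dots,\tau_d)$. In round $j$ the entry lies on the \emph{line}
\[
\ell=(g,\,x_1,\tau_1,\dots,x_{j-1},\tau_{j-1},\,i_{j+1},\dots,i_d).
\]
For every possible line, the payload supplies a monic polynomial $p'_\ell$ of degree $s$. We store, as one digit of $s\kappa=O(L)$ bits, the monic polynomial
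\begin{equation}\label{eq:line}
p_\ell(X)=p'_\ell(X)+\sum_{i\text{ on }\ell}\gamma_{i,j}\prod_{i'\text{ on }\ell,\ i'\ne i}(X-i'_j).
\end{equation}
The coefficient $\gamma_{i,j}\in\mathbb F_K$ is chosen so that $p_\ell(i_j)=x_j$, and entry $i$ stores it in place of $x_j$. Let $\tau_j$ be the index of $i_j$ among the at most $s$ roots of $p_\ell-x_j$.

From $\ell$ and $i_j$ we can recover $i_{j-1},\dots,i_1$ by taking the indicated roots, one probe each. Hence entries on one line have distinct $i_j$, and the coefficients are well defined. The same backward walk, followed by a check that entry $i$ exists and stores $g$, decides whether any entry lies on $\ell$ with a given $i_j$. Started from a value and a tag, it proves (a).

For (b), read $p_\ell$. For each possible $i_j$, read whether there is such an entry on $\ell$ and, if so, its coefficient. Then solve~\eqref{eq:line} for $p'_\ell$. This is easy, because Kronecker substitution reduces a product of polynomials over $\mathbb F_K$ to a product of integers.

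For (c), go through the rounds in order. For every entry whose value or line has changed, recompute its old and new lines by scanning all $K$ values of $i_j$. Do the same for every line whose payload has changed. Only entries on these lines can change $\tau_j$, so each round multiplies the number of affected entries by $O(s)$.
\end{proof}

Fix an absolute constant $c_0\ge1$ such that $K^{c_0}$ bounds the output length and running time of Lemma~\ref{lem:re} for the functions in Lemma~\ref{lem:table}(b).

\section{Index via Peeling}\label{sec:index}

This section proves the following lemma. In it, a \emph{random pair} $(S,Y)$ consists of $m$ independent uniform IDs and an independent uniform string.

\begin{lemma}[Index]\label{lem:index}
There are $m\in[2^L,2^{1.1L}]$, $U_0=2^{O(L)}$ and $H\le m$, and a data structure for pairs $(S,Y)$, where $S$ is a multiset of $m$ IDs from $[U_0]$ and $Y\in\{0,1\}^H$. Some pairs are \emph{bad} and cannot be stored. Every other pair has distinct IDs and determines a bijection from $S$ to the \emph{addresses} $[m]$.
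\begin{enumerate}[label=(\alph*),nosep]
\item The size is at most $\log(U_0^m/m!)+H+o(1)$. Encoding, decoding and recognizing bad pairs take $O(m^2)$ time.
\item Membership in $S$, the address of an ID, and the bits of $Y$ are local.
\item A random pair is bad with probability at most $m^{-20}$.
\item In a random pair, replacing one ID by a fresh uniform ID, or flipping a uniformly chosen bit of $Y$, takes expected time $L^{O(\log L)}$ and worst-case time $O(m^2)$. The operation reports all changes of addresses, or that the new pair is bad.
\item Such a flip changes the IDs at no more than $1/2$ of an address in $[H]$ in expectation. Here we count $H$ changed addresses if either pair is bad.
\end{enumerate}
\end{lemma}

\paragraph{Algorithm Framework.} In Sections~\ref{sec:peel}--\ref{sec:store} we encode $S$ together with a payload $Z$, whose parts are introduced as needed. Section~\ref{sec:read} converts $Z$ into $Y$, and Section~\ref{sec:update} handles updates. A pair is bad if any stated requirement fails.

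\paragraph{Tree Parameters.} Let $\xi=0.01/c_0$ and $d=\lceil0.52/\xi\rceil$, and let $c$ be a large constant depending only on $d$. Let $\lambda$ be the least power of two that is at least $L^{c+3}$, and let $\Lambda=\lambda^{\lceil10/\xi\rceil}$. Every $\nu\ge\Lambda$ satisfies $\lambda\le\nu^{0.001}$ and $\nu^\xi\ge L$. Factors written as $\poly(L)$ may depend on all these constants.

The universe is a row of \emph{cells} of $u=1/\eps$ elements each. A leaf consists of $\Lambda/\lambda$ consecutive cells and has \emph{quota} $\Lambda$. If the nodes of a level have quota $\nu$, then a node of the next level has $B$ children, where $B$ is the power of two in $[\nu^{0.01},2\nu^{0.01})$. Whenever we discuss an internal node, $\nu$ denotes the quota of its children. The last $b$ children form a \emph{region} with quota
\[
N_b=b\nu+\bigl\lceil bL\sqrt\nu\,\mathcal H_{b-1}\bigr\rceil,\qquad\text{where }\mathcal H_t=1+\tfrac12+\dots+\tfrac1t\text{ and }\mathcal H_0=0.
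\]
The region with $b=1$ is the last child, and the region with $b=B$ is the node itself. The root is on the first level with quota at least $2^L$. Its quota is $m$, and its universe is $[U_0]$. The quota per cell grows by a factor of at most $1+L^2/\sqrt\nu$ per level, so it always lies in $[\lambda,1.1\lambda]$.

A \emph{step} splits a region with $b\ge2$ into its first child, the \emph{near part}, and the other $b-1$ children, the \emph{far part}. It must remove
\[
k=N_b-N_{b-1}-\nu=L\sqrt\nu\,(\mathcal H_{b-1}+1)\pm1\le L^2\sqrt\nu
\]
IDs. A node is \emph{large} if $\nu\ge\Lambda^4$. The \emph{windows} of a large node are its descendants on the highest level with quota at most $\nu^{1/4}$. The windows of any other internal node are its leaves. In both cases the quota $\omega$ of a window is at least $\nu^{1/5}$.

\subsection{Peeling}\label{sec:peel}

Peeling gives every region a \emph{pool} of IDs whose size is its quota. The pool of the root is $S$. We require that $S$ has distinct IDs, and at most $2\lambda$ in each cell.

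Consider a step whose pool has $\nu+h$ IDs in the near part. We call $h$ the \emph{gate} and require $0\le h\le k$. The step owns $k$ \emph{ball pairs}, numbered $1,\dots,k$. Each consists of a near ball, whose \emph{target} is the near part, and a far ball, whose target is the far part. The near balls $h,h-1,\dots,1$ and the far balls $h+1,\dots,k$ are \emph{on}, and the others are \emph{off}. In the order listed, each on-ball removes one ID from its target. What remains in the two parts are their pools. The pool of a leaf is its \emph{base set}.

The pool of an on-ball is the set of IDs in its target just before it acts. Regardless of $h$, its size is $M=\nu+r$ for near ball $r$, and $M=N_{b-1}+k-r+1$ for far ball $r$. The pool of an off-ball is the pool of its target.

\paragraph{Tries.} A \emph{slot} of a pool is a pair $(z,i)$, where $z$ is a cell and $i\ge0$ is less than the number of the pool's IDs in $z$. The payload gives every ball a list of $T=90L$ \emph{tries}. A try is a bit string naming a child in the target, a cell of that child (the \emph{offset}), and an index in $[2\lambda]$. The number of children is rounded up to a power of two, so a try may name a nonexistent child. A uniform try is a slot of the ball's pool with probability at least $1/4$.

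The first try that is a slot is the ball's \emph{hit}, and we require that it exists. An on-ball with hit $(z,i)$ removes the ID of rank $i$ among its pool's IDs in $z$.

\paragraph{Holders.} Each ID ends up with a \emph{holder}. This is either the ball pair whose on-ball removed it, or a \emph{base holder}, given by a leaf and a rank in its base set. The set of holders of a ball's pool depends only on which ball it is and on whether it is on.

We match the slots of a pool with its holders, cell by cell. The holders of the pool's IDs in $z$ receive the slots $(z,0),(z,1),\dots$, with the base holders first, by rank, followed by the ball pairs in a fixed order. This matching ignores the positions of IDs inside a cell.

For a given ball, a holder is \emph{inner} if it belongs to a leaf or step within a window of the ball's node. Each window has $\omega$ inner holders, and their IDs lie in that window. If the target has $W$ windows and the pool has $M$ IDs, the bound on the growth of quotas gives
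\begin{equation}\label{eq:inner}
\omega W\le M\le\bigl(1+O(L^2/\sqrt\omega)\bigr)\,\omega W\le(1+\nu^{-0.09})\,\omega W .
\end{equation}

\subsection{Exchanging the Hit}\label{sec:exchange}

Storing both the tries and the removed ID would record the hit twice. We therefore overwrite the hit with other information. Every ball receives a \emph{spare number} $a\in[A]$. Here $A=M$ for an on-ball, and $A$ is the number of universe elements in the target for an off-ball. The ball turns its tries and $a$ into \emph{stored tries} and a \emph{point} $y$ of its target.

\begin{itemize}
\item \emph{On-ball.} The point $y$ is the removed ID, and the hit is replaced by the slot of holder number $a$. We number the holders of the pool so that the inner holders of window $t\in[W]$ get the $\omega$ numbers starting at $\lceil tM/W\rceil$. The other holders get the remaining numbers in a fixed way.
\item \emph{Off-ball.} Cut each window into $\omega$ equal intervals, one per inner holder, and a remainder of fewer than $\omega$ elements. View $a$ as an element of the target. Suppose that $a$ lies in the interval of a holder $\chi$, and that the hit is the slot of an inner holder $\chi'$. Then the hit is replaced by the slot of $\chi$, and $y$ is the element at the same position in the interval of $\chi'$. Otherwise the tries are unchanged and $y=a$.
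\end{itemize}

A slot is only ever replaced by a slot, so the first stored try that is a slot marks the position of the hit. In particular, the map of an off-ball is an involution. Its purpose is to make an off-ball point to the same windows as it would if it were on.

\paragraph{Spare Numbers.} The ranges $A$ depend on the gate, but their product compensates exactly for the cost of encoding the gate. Let $v$ be the size of the universe of a child, and let $v'=(b-1)v$. For a pool of independent uniform IDs, the probability $p(h)$ of gate $h$ and the product $\Pi(h)$ of the $2k$ ranges are
\[
p(h)=\frac{N_b!\;v^{\nu+h}\,v'^{\,N_{b-1}+k-h}}{(\nu+h)!\,(N_{b-1}+k-h)!\,(bv)^{N_b}},\qquad
\Pi(h)=\frac{(\nu+h)!}{\nu!}\cdot\frac{(N_{b-1}+k-h)!}{N_{b-1}!}\cdot v^{k-h}v'^{\,h}.
\]
Write $\Vol(\rho)=|\rho|^N/N!$ for a region $\rho$ of quota $N$. Then
\begin{equation}\label{eq:vol}
p(h)\,\Pi(h)=(vv')^k\cdot\frac{\Vol(\text{near part})\Vol(\text{far part})}{\Vol(\text{region})}=:\Psi,
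\end{equation}
which does not depend on $h$. The next lemma, proved in Appendix~\ref{app:gate}, turns this identity into an encoding.

\begin{lemma}[Gate]\label{lem:gate}
Each step can be given a payload and a list of digits, where the size of the digits minus the length of the payload is $-\log\Psi+O(k\eps)$, so that the following holds for gates with $p(h)\ge\eps$.
\begin{enumerate}[label=(\alph*),nosep]
\item The gate and the payload determine the digits and the spare numbers, or a failure. For a uniform payload, up to statistical distance $O(k\eps)$, there is no failure and the spare numbers are independent and uniform.
\item The gate is local. Each payload bit is an easy function of at most three spare numbers and $O(L^5)$ local bits. There are $O(kL^5)$ payload bits, and each spare number is used by $O(L^5)$ of them.
\item Changing the gate by one, or flipping a payload bit, takes $\poly(L)$ time and changes the local bits in (b) for $\poly(L)$ payload bits. Only $O(L)$ \emph{touched} balls can switch on or off or change their spare numbers. They are determined by the two gates, or by the position of the flipped bit.
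\item For each ball, the payload alone determines a number $\phi\in[0,1)$ with $|a/A-\phi|\le1/A+O(\eps)$. For a uniform payload, $\phi$ is uniform on a grid of spacing at most $\eps$.
\end{enumerate}
\end{lemma}

We require that $p(h)\ge\eps$ and that no failure occurs.

\subsection{Storage Structure}\label{sec:store}

The memory has four parts.
\begin{enumerate}
\item Every base set is stored by Lemma~\ref{lem:small}(a), and must be admissible.
\item Every step stores the digits of Lemma~\ref{lem:gate}.
\item The stored tries and points are called \emph{pointers}. A node has at most $2L^2\sqrt\nu\,B(T+1)\le\nu^{0.52}$ of them. Let $K=2^{\lceil\xi\log\nu\rceil}$, so that $K^d\ge\nu^{0.52}$ and $K^{d+2}\le\nu^{0.6}$. The leading $\log K^{d+2}$ bits of a pointer's offset are its \emph{coarse value}. The coarse values of a node go into one pointer table, which must not be crowded. The rest of each pointer is stored explicitly. In a large node, each child has at least $\nu^{3/4}/2$ windows, so a pointer's window determines its coarse value.
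\item Every cell $z$ has $P\le L^{O(d)}$ \emph{ports}, with $P$ as in Lemma~\ref{lem:small}(b), including one for each combination of a level and a tag. A port is \emph{occupied} if the point of an on-ball of that level lies in $z$ and has that tag. By Lemma~\ref{lem:table}(a), this ball is unique and can be found locally. The payload gives every port a number in $[u]$. For an occupied port, we swap this number with the last $\log u$ bits of the point. The resulting $P$ port numbers must form an admissible set, and we store them as a set and a permutation.
\end{enumerate}
The payload $Z$ consists of the tries, the payloads of steps and tables, and the original port numbers.

\paragraph{Queries and Addresses.} To look up an ID, we first search the base set of its leaf. If it is not there, we search for its last $\log u$ bits among the port numbers of its cell. This gives at most one port, and the ID is present exactly when that port is occupied. So the holder of an ID is local. Reversing these lookups shows that the ID of a holder is local too.

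Let $\mu$ be the power of two in $[L^2,2L^2)$. Cut each leaf into $\Lambda/\mu$ equal \emph{strips}, and require every strip to contain a base ID. Let $H\ge m/(3L^2)$ be the total number of strips. The smallest base ID of strip $t$ gets address $t\in[H]$. The other base IDs of a leaf fill a fixed block of addresses in sorted order, and every ball pair has a fixed address. Addresses are local, by rank queries.

\paragraph{Redundancy Analysis.} We compute the size of the memory minus $|Z|$. Tries and table payloads cancel exactly, and ports cancel up to $\eps\poly(L)$ per cell. The points of a step have size $k\log(vv')$. By Lemma~\ref{lem:gate} and~\eqref{eq:vol}, the step therefore contributes
\[
\log\Vol(\text{region})-\log\Vol(\text{near part})-\log\Vol(\text{far part})+O(k\eps).
\]
A leaf contributes at most $\log\Vol(\text{leaf})+\eps\poly(L)$. The sum telescopes to at most
\begin{equation}\label{eq:size}
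\log(U_0^m/m!)+o(1).
\end{equation}

\begin{claim}\label{clm:good}
If $S$ consists of independent uniform IDs and $Z$ is uniform, then all requirements hold with probability at least $1-m^{-20}$.
\end{claim}

\begin{proof}
Treat the spare numbers as exactly uniform, and extend each list of tries to an infinite one. This costs $O(k\eps)$ per step and $(3/4)^T\le\eps$ per ball.

Given its pool, the hit of a ball is a uniform slot. So an on-ball removes a uniformly chosen member of its pool. By induction, conditioned on the gates so far, the removed IDs and the remaining IDs are independent and uniform in their respective targets and regions. Each gate thus has distribution $p$. Its mean $N_b/b-\nu$ is at distance at least $L\sqrt\nu-2$ from both $0$ and $k$. By the Chernoff bound, the gate violates a requirement with probability at most $2^{-\Omega(L^2)}+(k+1)\eps$.

Now condition on $S$ and on the slots hit by all on-balls. For an on-ball, the position of the hit and the other tries are independent of which slot was hit. The exchange inserts an independent uniform slot, so the stored tries are again independent and uniform. An off-ball applies a fixed bijection to its uniform tries and spare number. Hence, given the gates, all pointers and base IDs are independent and uniform. So are the stored port numbers, because cells and tags do not depend on the last $\log u$ bits of any point.

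Lemmas~\ref{lem:small} and~\ref{lem:table} now bound the probabilities of inadmissible sets and crowded tables. An overfull cell or an empty strip has probability $2^{-\Omega(L^2)}$, and a repeated ID has probability at most $m^2\eps$. Since $\eps\le m^{-27}$, a union bound finishes the proof.
\end{proof}

\subsection{Reading the Payload in Constant Time}\label{sec:read}

We show that every bit of $Z$ is an easy function of a short list of local bits, which we call its \emph{inputs}. Original port numbers are local themselves. Table payloads are covered by Lemma~\ref{lem:table}(b). By Lemma~\ref{lem:gate}(b), it remains to recover the tries and the spare number of a ball.

The \emph{view} of a cell lists how many base IDs of its leaf lie before it and inside it, and the holder and ID at each occupied port. The inputs for a ball are the following, all of which are local:
\begin{itemize}[nosep]
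\item whether it is on, its pointers, and the views of their cells;
\item for an on-ball, the rank of $y$ in the base set of its leaf;
\item for an off-ball, the view of the cell of the holder whose interval contains $y$, if there is one;
\item for that holder, each holder in these views, and each base holder matched to a stored try: whether it belongs to the ball's pool, its number, and its interval.
\end{itemize}
From these we find the first stored try that is a slot, and its holder. For an on-ball, the number of this holder is $a$. The hit consists of the cell of $y$ and the rank of $y$ among the pool's IDs there. For an off-ball, we apply the involution again. This is an easy function of $O(TPL)$ bits.

Apply Lemma~\ref{lem:re} to each bit of $Z$. Let $Y$ be the concatenation of the output blocks of $\Phi$, and store the masks as one-bit digits. The input lengths above do not depend on $\lambda$ or $\Lambda$. So we can choose $c$ such that each cell and each ball accounts for at most $L^c$ bits of $Y$, and each table for at most $K^{d+1+c_0}L^c$ bits. The ports then account for at most $m/L^3$ bits in total. A node accounts for at most $\nu^{0.7}$ bits, and hence
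\begin{equation}\label{eq:share}
\text{a level with child quota $\nu$ accounts for at most $m\nu^{-0.3}$ bits of $Y$.}
\end{equation}
The total is less than $H$. We extend $Y$ to length $H$ with explicitly stored bits.

To encode a given pair $(S,Y)$, apply $\Dec$ to the blocks of $Y$ to obtain $Z$, encode $(S,Z)$, and solve for the masks. Every bit of $Y$ is local by Lemma~\ref{lem:re}(a). Each block is one bit longer than its mask, so the total size minus $H$ is still bounded by~\eqref{eq:size}. A uniform $Y$ gives a uniform $Z$. This proves parts (a)--(c) of Lemma~\ref{lem:index}.

\subsection{Updates}\label{sec:update}

We analyze three kinds of changes to a random $(S,Z)$:
\begin{enumerate}[label=(\Roman*),nosep]
\item replacing an ID by a fresh uniform ID;
\item replacing the tries of one specified ball by fresh uniform tries;
\item flipping a specified bit of $Z$ that is not part of a try.
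\end{enumerate}
Flipping a bit of $Y$ flips at most one bit of $Z$. If that bit is part of a try, we pass from the old tries to fresh ones, and from these to the new tries. Each of the two changes has the distribution of type II.

Compare the old and new runs of the peeling process. A ball pair is \emph{moved} if its on-ball, or the hit of that ball, differs between them. Let $D$ be one plus the number of moved ball pairs. A cell is \emph{dirty} if it contains the deleted or inserted ID, or the old or new hit of a moved ball pair. There are at most $2D$ dirty cells. In any other cell, the same balls remove the same IDs in both runs. For type III, $D=1$.

\begin{claim}\label{clm:moves}
Suppose a change of type I or II starts at a node of quota $N$, which is the root for type I. Then $\mathbb E[D]\le\Delta(N)$, where $\Delta(N)=(\log N)^{O(\log\log N)}$.
\end{claim}

\begin{proof}
Call two pools of equal size \emph{close} if their vectors of cell counts have $\ell_1$-distance at most $2$. We first show that the two pools of every region are close.

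Let a ball that is on in both runs meet close pools. If its hit is the same, the difference of the count vectors is unchanged. Otherwise the earlier of its two hits is the one slot that the other pool lacks. That surplus disappears, and the other removal creates at most one new surplus. So the pools stay close. The resampled ball of type II meets equal pools and also leaves close ones.

At a step with close pools, the gates differ by at most one. If they differ, each part has one extra ID in one of the runs. That run also has one extra on-ball for the part, which acts first and leaves close pools. This proves closeness.

Call a region \emph{disturbed} if both runs reach it and its two count vectors differ. The joint distribution of these vectors is invariant under permutations of the region's cells. Indeed, the target of each ball in a step above the region either contains the region or is disjoint from it. So we can apply the permutation to the IDs and to the tries of all those balls, without changing their distribution or the gates above. Hence, for a region with $b$ children,
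\[
\Pr[\text{the count vectors differ in its first child}]\le\frac2b\,\Pr[\text{the region is disturbed}].
\]
Unless the resampled ball belongs to this step, the event on the left is necessary both for a changed gate and for a disturbed first child. Regard the starting node as disturbed. Summing over $b$, a disturbed node has at most $2\mathcal H_B+1=O(\log N)$ disturbed children and changed gates in expectation.

Any other ball that is on in both runs changes its hit only if a try equals one of two slots, which are determined before it acts. This has probability at most $2T/\nu$, so a disturbed node has $O(\nu^{-0.4})$ such balls in expectation. Finally, the logarithm of the quota grows by a factor of at least $1.01$ per level, so there are $O(\log\log N)$ levels below the starting node.
\end{proof}

The proof also bounds the expected numbers of disturbed nodes and of changed gates by $\Delta(N)$. We next show that pointer tables are rarely written.

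\begin{claim}\label{clm:coarse}
In the setting of Claim~\ref{clm:moves}, fix a level of large nodes with child quota $\nu$. Apart from the resampled ball, the expected number of its balls with a changed coarse value is $O(\nu^{-0.08}\Delta(N))$.
\end{claim}

\begin{proof}
Call a ball \emph{regular} in a run if its point lies in the window of its hit, and the try replacing its hit lies in window $\lfloor\phi W\rfloor$ of its target. If a ball is regular in both runs and its hit is the same try, then its coarse values are unchanged. This holds even if it switches on or off.

First consider the $O(L)$ balls touched by a changed gate. They are determined by the two gates, which do not depend on the tries or the payload of their step. By~\eqref{eq:inner} and Lemma~\ref{lem:gate}(d), the spare number selects an inner holder of window $\lfloor\phi W\rfloor$, except with probability $O(\nu^{-0.09})$. The hit of an off-ball is the slot of a uniform holder, which is inner except with probability $\nu^{-0.09}$. Moreover, the two pools of a touched ball do not depend on its own tries, and differ in $O(k)$ slots. So its hit changes with probability $O(Tk/\nu)$. In total, touched balls contribute $O(L\nu^{-0.09}\Delta(N))$.

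An untouched ball keeps its spare number $a$ and stays on or off. If it is on, a coarse value changes only if its hit changes or holder number $a$ is a moved ball pair. The first case contributes $O(\nu^{-0.4}\Delta(N))$, by the previous proof. For the second case, note that the peeling process does not use the payloads of steps. Given both runs, $a$ therefore selects a particular holder with probability $O(1/\nu)$. Each holder is in the pools of at most $\nu^{0.52}$ balls of this level, so this case contributes $O(\nu^{-0.4}\Delta(N))$.

If the ball is off, a coarse value changes only if one of its tries lies in a dirty cell. Neither run uses these tries, and a try names a given cell with probability at most $2\lambda/\nu$. This contributes $O(\lambda\nu^{-0.48}\Delta(N))$.
\end{proof}

\paragraph{Update Algorithm.} We leave the old memory intact until all changes have been computed. By Section~\ref{sec:read}, the old tries and spare number of any ball, and the old contents of any cell, can be recovered in $\poly(L)$ time. By Lemma~\ref{lem:table}(a), we can also list the $\poly(L)$ balls of a node that have a pointer into a given window, in $\poly(L)$ time. The exchange ensures that this list includes every ball with an original try in that window.

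\begin{enumerate}
\item Follow the two cells whose counts differ through the peeling process. The next event is either a step whose near part contains one of them, or a ball with a try in one of them. The former is found by arithmetic, and the latter by listing. The differing cells change, and the trace branches, only at moved ball pairs. This finds all moved ball pairs and changed gates in $D\poly(L)$ time.
\item Redo the removals in the dirty cells, re-encode their leaves, and list the changed addresses. Update the gates and spare numbers by Lemma~\ref{lem:gate}(c).
\item Redo the exchange for every ball that is resampled, is touched, or has a pointer into a window containing a dirty cell. No other pointer changes, since the matching of slots and holders is unchanged in a leaf without dirty cells.
\item Update the pointer tables. Re-encode the ports of every cell where an occupying ball, its ID, its tag or a port payload has changed.
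\item For each bit of $Z$ whose inputs have changed, read its old block of $Y$ and solve for a new mask. Do the same for the block containing the flipped bit, after flipping it. The affected bits are those of the re-encoded ports, those reported by Lemmas~\ref{lem:table}(c) and~\ref{lem:gate}(c), and those that use the inputs of an affected ball. Such a ball was either handled in step 3 or points into a window with a re-encoded cell, so it is found by listing.
\end{enumerate}

All requirements are checked on the recomputed parts. If a check fails, or after $m^2$ time, we start over and encode from scratch. By Claim~\ref{clm:good}, bad pairs add only $o(1)$ to the expected time.

Otherwise the time is $D\poly(L)$, plus $K^{c_0}\poly(L)\le\nu^{0.01}\poly(L)$ for each changed coarse value or modified table block. In a node that is not large, this extra cost is $\poly(L)$. For large nodes we apply Claim~\ref{clm:coarse}. A change of type I thus takes expected time $\Delta(m)\poly(L)=L^{O(\log L)}$.

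A flipped bit belonging to a level with child quota $\nu$ may cost a further $\nu^{0.01}\poly(L)$ at its own node. By~\eqref{eq:share}, a uniformly chosen bit of $Y$ belongs to that level with probability at most $3L^2\nu^{-0.3}$. This proves (d).

For (e), a dirty cell gains or loses $O(P)$ base IDs, and each of these affects one strip. Only bits of tries create dirty cells. Also, $\Delta(N)\le\nu^{0.01}$ for a node with quota $N$ and child quota $\nu\ge\Lambda$. Hence the expected number of changed addresses in $[H]$ is at most
\[
O(Hm^{-20})+\sum_{\text{levels}}3L^2\nu^{-0.3}\cdot O(P\nu^{0.01})=o(1).
\]
This completes the proof of Lemma~\ref{lem:index}.

\section{Dictionary via Chained Indexes}\label{sec:dict}

We now prove Theorem~\ref{thm:main}, using three known results.
\begin{itemize}[nosep]
\item An array of $G\le\poly(n)$ symbols from an alphabet of size $r\le\poly(n)$ fits in $G\log r+O(\log^2n)$ bits, with worst-case constant-time reads and writes~\cite{DPT}.
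\item There are hash functions from a polynomial domain to any cyclic group of polynomial size that take $O(1)$ time and $O(\sqrt n)$ bits, and are $n^{\Omega(1)}$-wise independent with high probability~\cite{Sie,Tho}.
\item There is a dictionary using $O(1)$ words per item, with worst-case constant-time queries and expected constant-time updates~\cite{DM}. We use one as a \emph{stash}.
\end{itemize}

\subsection{Hashing and ID-Quotient Separation}

Let $L=\lfloor\delta_0\log n\rfloor$, take $m,U_0,H$ from Lemma~\ref{lem:index}, and put
\[
G=m\Bigl\lceil\frac{n}{m(m-m^{2/3})}\Bigr\rceil,\qquad Q=\Bigl\lceil\frac U{GU_0}\Bigr\rceil.
\]
Choose the constant $\delta_0>0$ so small that $m\le n^{0.1}$, $Q\ge m^{30}$, all tables occupy $O(\sqrt n)$ bits, and the hash functions are $m^4$-wise independent. Write a key as $(g,x,q)\in[G]\times[U_0]\times[Q]$. Following the use of Feistel permutations in~\cite{ANS,LLYZ24}, apply three invertible rounds with independent hash functions:
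\[
g\gets g+f_1(x,q)\bmod G,\qquad q\gets q+f_2(g,x)\bmod Q,\qquad x\gets x+f_3(g,q)\bmod U_0.
\]
The results are the key's \emph{group}, quotient and ID. Every $m$ consecutive groups form a \emph{chain}.

Fix a key set. Keys with equal $(x,q)$ go to different groups. So the size of a group is a sum of $m^4$-wise independent indicators, with mean at most $m-m^{2/3}$. By the Chernoff bound for limited independence~\cite{SSS}, with high probability no group has more than $m$ keys. Given this, the second round makes the quotients distinct within each group of a given chain, except with probability $m^3/Q$. The third round then makes all IDs in that chain independent and uniform.

A group with $t\le m$ keys is padded with \emph{dummies} numbered $t+1,\dots,m$. Further independent hash functions give each group its dummy IDs, a uniform \emph{shift} in $[H]$, and a uniform \emph{pad} in $\{0,1\}^H$.

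\subsection{Construction of the Whole Dictionary}

Each group stores its number of keys, an index of its $m$ IDs, and an array with one \emph{record} per address. A record is either a quotient and a value, or a dummy symbol. We write it as one bit and a number below $\lceil(QV+1)/2\rceil$.

The bits of the first $H$ records form the group's \emph{exported string}, and are omitted from its array. The next group in the chain rotates this string by its shift, adds its pad modulo $2$, and uses the result as its string $Y$. The first group of a chain uses its pad alone. The last group stores its exported string explicitly.

A group is \emph{bad} if it has more than $m$ keys or its pair $(S,Y)$ is bad. A bad group is flagged and exports zeros. It keeps its key-value pairs, linked in a list, and its string $Y$ in the stash.

All groups have the same list of radices. For each position in this list, we store that digit of all $G$ groups in one array of~\cite{DPT}.

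\paragraph{Redundancy Analysis.} The $H$ bits of $Y$ in the index cancel the $H$ omitted bits. Since $m!\ge(m/e)^m$ and $Gm\ge n$, one group costs
\[
\log\frac{U_0^m}{m!}+m\log(QV+2)+O(\log n)\le m\log\frac{eUV}n+O(\log n)
\]
bits. We have $Gm=n+O(nm^{-1/3})$, and
\[
\mathcal B(U,V,n)\ge n\log(eUV/n)-O(n^2/U+\log n).
\]
The explicitly stored exported strings take $O(n/m)$ bits in total.

It remains to bound the stash. Condition on $f_1$, with no group above $m$ keys. By Lemma~\ref{lem:index}(c), a chain contains a bad group with probability at most $m^{-10}$. This event depends on $O(m^2)$ hash values that no other chain uses, so these events are $m$-wise independent. By the $m$-th factorial moment, more than a $1/m$ fraction of them occur with probability at most $(2m^{-9})^m$. Thus the stash has $O(n/m)$ words with high probability.

The redundancy is $O(nm^{-1/3}\log n+n^2/U+\sqrt n)=O(n^{1-\delta})$ for a constant $\delta>0$. This also covers the working memory of $O(m^4)$ words.

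\subsection{Query, Insertion, and Deletion}

A query hashes its key. If the group is bad, it consults the stash. Otherwise it looks up the ID, reads the record at the resulting address, and compares quotients. A dummy never matches. If the address is below $H$, one bit of the record is read from the next group's $Y$, or from the explicit string at the end of the chain. That bit is local in the next index or lies in the stash, so no further group is involved. The query is always correct and takes $O(1)$ time in the worst case.

An insertion replaces the first dummy of the group by the new key, and a deletion does the reverse. We update the index and move the records whose addresses have changed. Once this group is finished, we apply the changes of its exported string to the next group, one bit at a time in order of address. We continue in this way along the chain. A group that becomes bad is moved to the stash. A bad group with at most $m$ keys attempts to encode itself after each change.

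Apart from the expected constant cost per stash operation, this takes $O(m^4)$ time in the worst case. So we may ignore failures of the hash functions and of the first two hashing rounds. The first change then has the distribution in Lemma~\ref{lem:index}(d). In expectation it takes $L^{O(\log L)}$ time and changes $L^{O(\log L)}$ exported bits.

For a later group, condition on the IDs, shifts and pads of all earlier groups. This fixes the sequence of strings it receives. Its pad makes each intermediate $Y$ uniform, and its shift makes each flipped position uniform and independent of $(S,Y)$. By Lemma~\ref{lem:index}(d) and (e), each flip takes $L^{O(\log L)}$ expected time, and causes at most $1/2$ flips in the next group in expectation. The total expected time is a geometric series with sum
\[
L^{O(\log L)}=(\log n)^{O(\log\log n)}.
\]
This proves Theorem~\ref{thm:main}.

\appendix

\section{Proof of the Small-Set Lemma}\label{app:small}

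We prove Lemma~\ref{lem:small}. A \emph{code} for a finite family is an injection into $\{0,1\}^M\times[K]$ with $K\le2^{O(L)}$. The second component is the \emph{spill}, and $2^MK$ is the \emph{cost}. We use two operations, called concatenation and fusion in~\cite{Yu}.

\paragraph{Products.} Given $\poly(L)$ codes, concatenate their bit strings. Merge consecutive spills into numbers $z_i\in[K_i]$ with $\eps^{-2}\le K_i\le2^{O(L)}$, and a leftover of radix below $\eps^{-2}$. Process the $z_i$ in order with a carry $y\in[C]$, starting from $C=1$. Choose $\ell$ so that $A=\lfloor2^\ell/C\rfloor$ lies between $\sqrt{K_i}$ and $4\sqrt{K_i}$. Append the $\ell$-bit number $y+C\cdot(z_i\bmod A)$, and let $\lfloor z_i/A\rfloor$ be the new carry. This multiplies the cost by at most $(1+1/A)(1+A/K_i)=1+O(\eps)$. The last carry and the leftover form the new spill. Each $z_i$ is recovered from two consecutive appended numbers, or from the last one and the spill.

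\paragraph{Unions.} Consider $2^{O(L)}$ codes for disjoint families, indexed by \emph{headers}. Let $M$ be the largest length of their bit strings minus $C'L$, or zero if this is negative. Pad shorter strings to length $M$, and move the excess bits of longer strings into their spills. The new spill encodes the header and the enlarged spill. For a large constant $C'$, the new cost is at most $1+\eps$ times the sum of the costs.

\medskip
In both operations, a probe to a component is simulated by $O(1)$ probes. So nesting them to constant depth preserves locality and loses $\eps\poly(L)$ bits. Let $b=2^{\lfloor(\log L)/4\rfloor}$.

\paragraph{Sets.} Split $[u]$ into $b$ equal parts, recursively, until there are at least $t$ parts. This takes $O(1)$ levels. At each split, the header is the vector of counts, and we take the product of the codes of the parts. In a bottom part, the header is the binary trie of the shortest distinguishing prefixes, and the components are the remaining suffixes. A set is admissible if every such trie has at most $C''L$ nodes, for a large constant $C''$. There are then $2^{O(L)}$ possible headers. Rank and select read $O(1)$ headers and at most one suffix. The number of admissible sets is at most $u^t/t!$.

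Now draw $t$ independent uniform elements. They are distinct except with probability $t^2\eps$. A bottom part receives at least $j$ of them with probability at most $1/j!$, which is below $\eps$ for some $j=O(L/\log L)$. Insert its elements one at a time. The longest prefix that a new element shares with an earlier one exceeds $\log j+x$ with probability at most $2^{-x}$. The insertion adds at most that prefix length plus two nodes. By the tail bound for sums of geometric variables, the trie has $O(j\log j+L)=O(L)$ nodes, except with probability $\eps$.

\paragraph{Permutations.} Let $P$ be the least power of $b$ that is at least $t$. To encode a string over $[b]$ with a known histogram, split it recursively into $b$ equal blocks, using their histograms as the header. A header has $O(b^2\log L)\le L$ bits, and access, rank and select are local. A permutation of $[b^i]$ corresponds to the string of leading base-$b$ digits of its values, together with $b$ permutations of $[b^{i-1}]$. Recursing on $i$, we evaluate $\pi$ by access and rank, and $\pi^{-1}$ by select. \qed

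\section{Proof of the Gate Lemma}\label{app:gate}

We prove Lemma~\ref{lem:gate}. Order the balls as near $1$, far $1$, near $2$, far $2$, and so on, and make them the vertices of a balanced binary search tree. For a ball $\beta$, let $F_\beta(h)$ be the product of $A_{\beta'}(h)/A_{\beta'}(0)$ over all $\beta'$ in its subtree. A complete ball pair $r$ contributes $1$ if $r>h$, and otherwise
\[
\frac{(\nu+r)(b-1)}{N_{b-1}+k-r+1}=1\pm O(k/\nu).
\]
A subtree splits at most two ball pairs, and a single ball contributes $2^{\pm O(L)}$. Hence $|\log F_\beta|=O(k^2/\nu+L)\le J/2$, where $J=L^5$. Put $C_\beta=\lfloor2^JF_\beta(h)\rfloor$.

Add a new root $*$ above the old root $\beta_0$, with $C_*=1$. The step stores a digit in $[\eps^{-2}]$, in which each permitted gate $h$ owns an interval of length $A_*=\lfloor\eps^{-2}p(h)\rfloor$. The position $a_*$ within this interval serves as the spare number of $*$.

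Every vertex also stores a \emph{buffer} in $[Q_\beta]$. The radices do not depend on $h$, and satisfy
\[
A_\beta(0)\,Q_\beta=(1\pm\eps)2^{4J}\quad(\beta\ne*),\qquad A_*F_{\beta_0}Q_*=(1\pm O(\eps))2^{4J}.
\]
The second condition can be met because $p(h)F_{\beta_0}(h)=\Psi/\Pi(0)$ by~\eqref{eq:vol}. We take each $Q_\beta$ to be an $O(L)$-bit integer times a power of two, so that buffers split into digits.

Let $z_\beta=a_\beta Q_\beta+(\text{buffer of }\beta)\in[A_\beta Q_\beta]$. Define $o_\beta$ as the mixed-radix number whose leading digit is $\lfloor z_\beta/C_\beta\rfloor$, followed by $z_{\beta'}\bmod C_{\beta'}$ for each child $\beta'$. The map $(z_\beta)\mapsto(o_\beta)$ is a bijection on tuples of nonnegative integers. Moreover,
\begin{equation}\label{eq:range}
\frac{A_\beta Q_\beta}{C_\beta}\prod_{\beta'\text{ child of }\beta}C_{\beta'}=(1\pm O(\eps))\,2^{t_\beta},
\end{equation}
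where $t_*=5J$, and $t_\beta=(3+j)J$ for a ball with $j$ children. The payload is the list of $t_\beta$-bit numbers $o_\beta$. A failure means that some resulting $z_\beta$ is out of range. Multiplying~\eqref{eq:range} over all vertices gives
\[
\eps^{-2}\,\Psi\prod_\beta Q_\beta=(1\pm O(k\eps))\,2^{\sum_\beta t_\beta},
\]
which is the claimed size.

For (a), note that $A_\beta Q_\beta/C_\beta\ge1/\eps$. Round each range $A_\beta Q_\beta$ down to a multiple of $C_\beta$. The bijection maps the resulting box onto another box. The sides of these boxes are within factors $1\pm O(\eps)$ of $A_\beta Q_\beta$ and of $2^{t_\beta}$, respectively. This gives statistical distance $O(k\eps)$.

For (b), $o_\beta$ is computed by division from the spare numbers, buffers and radices of $\beta$ and its children. The radices $C_\beta$ are tabulated functions of $h$, so their bits are local.

For (c), $z_\beta$ is determined by $o_\beta$, the payload of its parent, and the adjacent radices. Changing $h$ by one changes $C_\beta$ only on the paths from the two switched balls to the root. The touched balls are those on these paths and their children. Flipping a bit of $o_\beta$ affects only $\beta$ and its children.

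For (d), let $\phi=o_\beta/2^{t_\beta}$. By~\eqref{eq:range}, $\phi=z_\beta/(A_\beta Q_\beta)\pm O(\eps)$, and this fraction lies within $1/A_\beta$ of $a_\beta/A_\beta$. \qed

\end{document}
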